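\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Berk}{\mathbf{P}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\newcommand{\etop}{e_{\mathrm{top}}}
\newcommand{\PrePer}{\operatorname{PrePer}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title[Linear growth of preperiodic points]{Linear growth in the degree for rational preperiodic points over function fields}
\author{Claude}
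\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex curve of genus $g$, and let $B_d(K)$ be the supremum of the number of $K$-rational preperiodic points of a non-isotrivial rational map of degree $d$ over $K$. We determine the order of growth of $B_d(K)$ as $d\to\infty$, which answers the function field form of a question of Doyle and Hyde. The growth is linear, with bounds for the slope that do not depend on $K$:
\[
3d\le B_d(K)<\max\{20d,\ C(g+1)^2\},
\]
where $C$ is an absolute constant. For periodic points, $20d$ can be replaced by $10d$. No assumption is made on the places of bad reduction. The proof compares two estimates for the way rational points cluster at the places of $K$. One comes from dynamical Green's functions on the Berkovich line and is uniform in $d$. The other is a Hirzebruch-type inequality for sections of a ruled surface with arbitrary tangencies.
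\end{abstract}

\maketitle

\section{Introduction}

\subsection{Terminology}\label{TermSection}

We write $K=\CC(T)$, where $T$ is a smooth connected projective complex curve of genus $g$. The places of $K$ are the points $v\in T$, with absolute values $|x|_v=\exp(-\ord_v x)$.

Let $f\in K(z)$ have degree $d\ge 2$, and let $\PrePer(f,K)$ be the set of points of $\PP^1(K)$ with finite forward orbit. We call $f$ \emph{isotrivial} if it is conjugate over $\bar K$ to an element of $\CC(z)$. This happens exactly when all cross-ratios of preperiodic points in $\PP^1(\bar K)$ are constant. Indeed, the preperiodic points of a map in $\CC(z)$ are constant, and a rational function which takes infinitely many constants to constants lies in $\CC(z)$. In particular, the iterates of a non-isotrivial map are non-isotrivial.

\subsection{The number of preperiodic points as a function of the degree}

Morton and Silverman \cite{MS} conjectured that a rational map of degree $d$ over a given number field has a bounded number of rational preperiodic points. Doyle and Hyde \cite[Questions 1.1 and 1.5]{DH}, who work with polynomials over $\QQ$, asked for the order of growth of the optimal bound as $d\to\infty$. Interpolation shows that it is at least linear. We consider the same question over $K$, for all rational maps. Put
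\[
B_d(K)=\sup\{\#\PrePer(f,K)\;:\; f\in K(z)\text{ non-isotrivial},\ \deg f=d\}.
\]

\begin{theorem}\label{MainTheorem}
There is an absolute, effectively computable constant $C$ such that the following hold for every $K$ and every $d\ge2$.
\begin{itemize}
\item[(a)] We have $3d\le B_d(K)<\max\{20d,\ C(g+1)^2\}$.
\item[(b)] If $f\in K(z)$ is non-isotrivial of degree $d$, then
\[
\#f(\PrePer(f,K))<\max\{10d,\ C(g+1)^2\}.
\]
In particular, this bounds the number of $K$-rational periodic points.
\end{itemize}
\end{theorem}

\begin{remark}
(i) Thus $3\le B_d(K)/d<20$ for all $d\ge C(g+1)^2$. We do not know whether $B_d(K)/d$ converges. The constant $C$ given by the proof is very large, and we have not tried to reduce it.

(ii) The order of growth is also linear for polynomials. If $t\in K$ is non-constant, the polynomial $az^d+b$ which fixes $1$ and $t$ is non-isotrivial, and the $2d$ roots of $(z^d-1)(z^d-t^d)$ are preperiodic.

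(iii) Our bound depends on the genus of $T$. The strong form of the geometric uniform boundedness conjecture \cite{JX} asks for a bound in terms of $d$ and the gonality of $T$, and we do not prove that here.
\end{remark}

The question over $\QQ$ remains open, but Theorem~\ref{MainTheorem} has the following consequence for families over number fields.

\begin{cor}
Let $k$ be a number field, let $f\in k(t)(z)$ be non-isotrivial of degree $d\ge C$, and let $\ell\ge1$. There are only finitely many $\tau\in k$ for which the specialization $f_\tau$ has $20d$ points in $\PP^1(k)$ whose orbits have at most $\ell$ elements.
\end{cor}

\begin{proof}
Discard the finitely many $\tau$ for which $f_\tau$ is not a map of degree $d$. The tuples $(\tau,x_1,\ldots,x_{20d})$, in which the $x_i$ are distinct and have $f_\tau$-orbits of size at most $\ell$, form a variety which is quasi-finite over the $t$-line. Over the function field of any one-dimensional geometric component, $f$ has $20d$ rational preperiodic points. By Theorem~\ref{MainTheorem} such a component has genus at least $2$, and Faltings' theorem \cite{Faltings} applies.
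\end{proof}

The finiteness of $\PrePer(f,K)$ for a single non-isotrivial map is due to Benedetto \cite{BenedettoFF} for polynomials and to Baker \cite[Theorem 1.6]{Baker} in general. Uniform bounds along one-parameter families were proved by Nguyen and Saito \cite{NS} for Latt\`es maps, by Doyle and Poonen \cite{DP} for $z^d+c$, and by Ji and Xie \cite{JX} for an arbitrary curve in the moduli space. These bounds depend on $K$ only through its gonality, but they depend on the family. Looper \cite{Looper} obtained a uniform bound for polynomials of fixed degree assuming the $abcd$ conjecture, and Looper and Yap \cite{LY} recently proved uniform boundedness of torsion on abelian varieties over $K$.

The dependence on $d$ has mostly been studied over global fields, with the number $s$ of bad places held fixed. Benedetto \cite{BenedettoGlobal} proved a bound of size $O(d^2s\log s)$ for polynomials. For rational maps over number fields, Canci, Troncoso and Vishkautsan \cite{CTV} gave a bound which is quadratic in $d$, and linear when there is a rational cycle of length at least two, with constants depending on $s$.

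\subsection{Clusters and the canonical measure}\label{ClusterSection}

We will deduce Theorem~\ref{MainTheorem} in \S\ref{ProofSection} from two inequalities. To state them, let $\CC_v$ be the completion of an algebraic closure of $K_v$, let $\Berk_v$ be the Berkovich projective line over $\CC_v$, and give $\HH_v=\Berk_v\smallsetminus\PP^1(\CC_v)$ its path metric. Let $\mu_v$ be the canonical probability measure of $f$ on $\Berk_v$.

Choose a root $o_v\in\HH_v$ such that every component of $\Berk_v\smallsetminus\{o_v\}$ has measure at most $1/2$ (see \S\ref{BackgroundSection}). For $s\in\HH_v\smallsetminus\{o_v\}$, put
\[
D_s=\{z\in\Berk_v : s\in[o_v,z]\},\qquad m(s)=\mu_v(D_s)\le\tfrac12 .
\]
The symbol $\int\cdots\,ds$ will mean integration with respect to length on $\HH_v$, followed by summation over $v$. Our integrands always vanish outside a countable union of segments.

Fix the constants
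\[
\e=10^{-3},\qquad A=10^7 .
\]
We measure the bad reduction of $f$ by the quantity
\begin{equation}\label{Ndef}
N=N(f)=\int w\,ds,\qquad w=m\cdot\one_{m\ge(1-\e)/d}+100\cdot\one_{m\ge\e}.
\end{equation}
For large $d$, only discs of measure at least about $1/d$ contribute to $N$.

Let $X$ be a collection of $n$ points of $\PP^1(K)$, for the moment with repetitions allowed. Let $j(s)$ be the number of points of $X$ in $D_s$, and put
\[
i=\max\{j-1,0\},\qquad j^*=\min\{j,n-j\},\qquad \lambda=(n-1)m .
\]
Finally, for $k\ge1$ define
\[
\Theta_k(X)=\int m\,\min\{1,j/k\}\,ds .
\]
Thus $\Theta_1(X)$ is the integral of $m$ over the trees spanned by $X$ and the roots.

\begin{theorem}\label{DynTheorem}
Let $f$ be non-isotrivial of degree $d\ge2$. Then $0<N<\infty$. For every collection $X$ of $n$ points and every $k\ge1$,
\begin{align}
\Theta_k(X)&\le N+\Theta_{kd}(f(X)),\label{Recursion}\\
\Theta_1(X)&\le \left(2+2n/d^2\right)N,\label{MassBound}
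\end{align}
where $f(X)$ is counted with repetitions. If $X$ consists of $n\ge2$ distinct preperiodic points, then
\begin{equation}\label{Variance}
\int\left((i-\lambda)^2+i\right)ds\le 2(n-1)\,\Theta_1(X).
\end{equation}
\end{theorem}

This is proved in \S\ref{GreenSection}.

\subsection{Clusters and arrangements of sections}

The second inequality involves no dynamics. If $S\to T$ is a $\PP^1$-bundle with generic fiber $\PP^1_K$, we identify points of $\PP^1(K)$ with sections of $S$.

\begin{lemma}\label{ModelLemma}
Let $X\subset\PP^1(K)$ be a set of $n\ge4$ points. There is a bundle $S$ in which no point lies on more than $n/2$ of the sections in $X$. For any such $S$, let $\Pcal$ be the finite set of points $p$, proper or infinitely near, which lie on $j_p\ge2$ of these sections. Then, summing over ordered pairs in $X$,
\begin{equation}\label{Noether}
\sum_{x\ne y}x\cdot y=\sum_{p\in\Pcal}j_p(j_p-1).
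\end{equation}
Moreover, there are disjoint open segments $I_p$ $(p\in\Pcal)$ of length one in the trees $\HH_v$ such that almost all points of $I_p$ separate $X$ into the same two parts, of sizes $j_p$ and $n-j_p$, and $j^*\le1$ almost everywhere outside these segments.
\end{lemma}

Define $\psi(0)=\psi(1)=0$ and
\[
\psi(j)=\min\left\{\left(\tfrac14-\e\right)j^2,\ Aj\right\}-j\qquad(j\ge2).
\]

\begin{theorem}\label{GeomTheorem}
There is an absolute constant $n_0$ such that if $g\ge1$ and $X\subset\PP^1(K)$ is any set of $n\ge n_0$ points, then
\[
\int\psi(j^*)\,ds=\sum_{p\in\Pcal}\psi(j_p)\le 48A\,n\,(g-1).
\]
\end{theorem}

Lemma~\ref{ModelLemma} and Theorem~\ref{GeomTheorem} are proved in \S\ref{SurfaceSection}.

The function $\psi(j)$ is negative only for $j=2,3,4$. So Theorem~\ref{GeomTheorem} says that, up to a term involving the genus, large clusters must be offset by many small ones. For preperiodic points, \eqref{Variance} limits the number of small clusters. It also forces a disc of measure $1/d$ to contain about $n/d$ points on average. These requirements conflict once $n/d$ reaches $20$.

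\begin{remark}
(i) The method of summing local Green's functions over pairs of rational points and applying the product formula goes back to Hindry and Silverman \cite{HS}, who combine it with Szpiro's inequality. In dynamics it is due to Benedetto \cite{BenedettoFF,BenedettoGlobal} and Baker \cite{BakerAvg,Baker}. Inequalities \eqref{MassBound} and \eqref{Variance} take the place of the lower bound for Green's function sums in \cite{BakerAvg}, whose constant depends on the map. The expression of energy as an integral over the tree is found in the work of Favre and Rivera-Letelier \cite{FRL}.

(ii) Theorem~\ref{GeomTheorem} rests on Langer's orbifold Miyaoka--Yau inequality \cite{Langer}. For lines in the plane, the same tool gives the refinement of Hirzebruch's inequality due to Langer and Bojanowski, in which the expression $j^2/4-j$ already occurs; see \cite{Pokora}. Logarithmic Miyaoka--Yau inequalities for arrangements of sections were studied by Urz\'ua \cite{Urzua}.
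\end{remark}

\section{Proof of Theorem~\ref{MainTheorem}}\label{ProofSection}

In this section we take Theorem~\ref{DynTheorem}, Lemma~\ref{ModelLemma} and Theorem~\ref{GeomTheorem} for granted. The map $f$ is non-isotrivial, and ``$d$ is large'' means that $d$ exceeds a suitable absolute constant.

\subsection{A pointwise inequality}

For a set $X$ of $n$ points, put
\[
\Phi=(1+4\e)\left((i-\lambda)^2+i\right)+\psi(j^*).
\]

\begin{lemma}\label{PointwiseLemma}
If $d$ is large, the following hold at every point $s$.
\begin{itemize}
\item[(a)] If $n\ge20d$, then $\Phi\ge4.3\,(n-1)w$.
\item[(b)] If $n\ge10d$, then $\Phi\ge2.28\,(n-1)w$.
\item[(c)] If $n\ge6d$ and $j^*\le1$, then $(i-\lambda)^2\ge5(n-1)w$.
\end{itemize}
\end{lemma}

\begin{proof}
If $j^*\ge2$, then
\[
\psi(j^*)\ge 1-4\e-j^*\ge-(1+4\e)(j^*-1)\ge-(1+4\e)i .
\]
Hence we always have $\Phi\ge(i-\lambda)^2\ge0$, and clearly also $\Phi\ge\psi(j^*)$. We may therefore assume $w>0$. Since $d$ is large, this gives $m\ge(1-\e)/d$. So $\lambda$ is at least $19.9$, $9.9$ and $5.9$ in (a), (b) and (c) respectively.

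\emph{Case 1: $\lambda\ge10^8$.} By \eqref{Ndef} we have $5(n-1)w\le5(1+10^5)\lambda\le10^6\lambda$. If $|i-\lambda|\ge\lambda/2$, then $(i-\lambda)^2\ge10^6\lambda$, and all three assertions follow. Otherwise $j\ge\lambda/2$, and $n-j=n-1-i\ge\lambda/2$ because $n-1\ge2\lambda$. Thus $j^*\ge\lambda/2\ge5A$. Then (c) is vacuous, and $\Phi\ge\psi(j^*)=(A-1)j^*\ge10^6\lambda$.

\emph{Case 2: $\lambda<10^8$.} Since $n$ is large, we have $m<\e$ and $(n-1)w=\lambda$. If $j\le1$ or $j>n/2$, then $|i-\lambda|\ge\lambda$, so $(i-\lambda)^2\ge5\lambda$. This proves (c), and for (a) and (b) it leaves the range $2\le j\le n/2$. There $j^*=j$ and
\[
\Phi\ge(j-1-\lambda)^2-1+\min\left\{\left(\tfrac14-\e\right)j^2,\ Aj\right\}.
\]
If the minimum is $Aj$, then $j\ge4A$ and $\Phi\ge4A^2-1\ge5\lambda$. If not, minimizing over real $j$ gives
\[
\Phi\ge\frac{1/4-\e}{5/4-\e}\,(\lambda+1)^2-1\ge0.199\,(\lambda+1)^2-1 .
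\]
The last expression divided by $\lambda$ is increasing in $\lambda$. This quotient exceeds $4.3$ at $\lambda=19.9$ and exceeds $2.28$ at $\lambda=9.9$.
\end{proof}

\subsection{Bounding $N$ in terms of the genus}

\begin{proposition}\label{HeightProp}
Suppose that $g\ge1$ and that $d$ is large. If $\PrePer(f,K)$ contains $20d$ points, or contains $10d$ points with distinct images under $f$, then $N\le10^{10}(g-1)$.
\end{proposition}

\begin{proof}
Let $X$ be such a set, with $n=20d$ or $n=10d$. Inequality \eqref{Variance} and Theorem~\ref{GeomTheorem} give
\begin{equation}\label{Combined}
\int\Phi\,ds\le2.008\,(n-1)\Theta_1(X)+48A\,n(g-1).
\end{equation}

Suppose first that $n=20d$. Then $\Theta_1(X)\le2.01N$ by \eqref{MassBound}. Since $4.3-2.008\cdot2.01>0.1$, Lemma~\ref{PointwiseLemma}(a) and \eqref{Combined} yield
\begin{equation}\label{Margin}
0.1\,(n-1)N\le48A\,n(g-1).
\end{equation}

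Now suppose that $n=10d$ and that $Y=f(X)$ consists of $n$ distinct points. We claim that $\Theta_d(Y)\le0.07N$. In proving this, we let $i$ and $j$ refer to $Y$. By \eqref{MassBound} and \eqref{Variance},
\[
\Theta_1(Y)\le2.1N,\qquad\int(i-\lambda)^2\,ds\le42dN .
\]
Where $m\ge\e$, the integrand of $\Theta_d(Y)$ is at most $1/2\le w/200$. Where $m<\e$ and $j\ge1$, we have $\lambda\le10d\e$ and $j=1+i\le2+\lambda+(i-\lambda)^2$, so
\[
\frac{mj}{d}\le\left(\frac2d+10\e\right)m+\frac{\e}{d}(i-\lambda)^2 .
\]
Therefore
\[
\Theta_d(Y)\le\left(\frac1{200}+2.1\left(\frac2d+10\e\right)+42\e\right)N\le0.07N,
\]
as claimed. Now \eqref{Recursion} gives $\Theta_1(X)\le1.07N$. Since $2.28-2.008\cdot1.07>0.1$, Lemma~\ref{PointwiseLemma}(b) and \eqref{Combined} again yield \eqref{Margin}.

In both cases, \eqref{Margin} implies $N\le10^3A(g-1)$.
\end{proof}

\subsection{Bounding the number of points in terms of $N$}

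\begin{proposition}\label{CountProp}
Suppose that $d$ is large and that $X\subset\PrePer(f,K)$ has $n$ elements, where $10d\le n\le20d^2$. Then $n\le10^6(N+1)^2$.
\end{proposition}

\begin{proof}
By \eqref{MassBound} and \eqref{Variance}, the functions $i',\lambda'$ attached to any subset $X'\subset X$ with $n'\ge2$ elements satisfy
\begin{equation}\label{SubsetBound}
\int\left((i'-\lambda')^2+i'\right)ds\le84\,n'N .
\end{equation}

Choose $S$ for the set $X$ as in Lemma~\ref{ModelLemma}, and let $p\in\Pcal$ lie over $v$. The projection of $o_v$ to the closure of $I_p$ cuts $I_p$ into at most two pieces. On a piece of length at least $1/2$, the set $X\cap D_s$ is almost everywhere equal to a fixed set $X'$, with $n'\ge j_p$ elements. For this $X'$, on that piece,
\[
i'-\lambda'=(n'-1)(1-m)\ge n'/4 .
\]
So \eqref{SubsetBound} gives $n'^2/32\le84n'N$, and hence $j_p\le2688N$.

For $X$ itself we have $i\ge j_p-1$ almost everywhere on $I_p$, so \eqref{SubsetBound} also gives $\sum_p(j_p-1)\le84nN$. By \eqref{Noether},
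\begin{equation}\label{FewIntersections}
\sum_{x\ne y}x\cdot y\le3\cdot10^5\,nN^2 .
\end{equation}

The difference of two sections is numerically a multiple of a fiber, so $x\cdot y=(x^2+y^2)/2$. It follows that at most one section has negative self-intersection, and that each $x\in X$ with $x^2>0$ meets at least $n-2$ other members of $X$. By \eqref{FewIntersections}, there are at most $4\cdot10^5N^2$ sections of the latter kind.

Suppose that $n>10^6(N+1)^2$. Then at least $0.6n\ge6d$ members of $X$ have self-intersection zero. Let $X'$ consist of $n'=6d$ of them. They are pairwise disjoint in $S$, so Lemma~\ref{ModelLemma} shows that the function $j^*$ attached to $X'$ is at most $1$ almost everywhere. Lemma~\ref{PointwiseLemma}(c) and Theorem~\ref{DynTheorem} now give
\[
5(n'-1)N\le\int(i'-\lambda')^2\,ds\le2(n'-1)\left(2+12/d\right)N .
\]
This is impossible, because $0<N<\infty$ and $d$ is large.
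\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
For the lower bound, choose a non-constant $t\in K$. Let $M$ be the M\"obius transformation which takes $1,2^d,t^d$ to $1,2,t$, and put $f(z)=M(z^d)$. The $3d$ points $\zeta,2\zeta,t\zeta$ with $\zeta^d=1$ are mapped to the fixed points $1,2,t$. For $\zeta\ne1$ the cross-ratio of $1,\zeta,2,t$ is not constant, so $f$ is not isotrivial.

For the upper bounds we may assume $g\ge1$, since a field of genus zero has an extension of genus one. Fix an integer $C_0>10^{26}$ such that every degree which is at least $\sqrt{C_0/20}$ is large in the above sense.

Suppose that $f$ has $n=\max\{20d,\ C_0g^2\}$ rational preperiodic points. Choose $a\ge1$ with $20d^a\le n<20d^{a+1}$. The $a$-th iterate $f'$ of $f$ is non-isotrivial by \S\ref{TermSection} and has the same preperiodic points. Its degree $d'=d^a$ satisfies $20d'\le n\le20d'^2$, so $d'$ is large. Applying Propositions~\ref{HeightProp} and~\ref{CountProp} to $f'$, we find
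\[
n\le10^6\left(N(f')+1\right)^2\le10^{26}g^2<C_0g^2,
\]
a contradiction. Hence $B_d(K)<\max\{20d,\ C_0g^2\}$, which proves (a).

If $10d\le C_0g^2$, this bound gives (b) with $C=2C_0$. If $10d>C_0g^2$, then $d$ is large. If there were $10d$ preperiodic points with distinct images, the two propositions, applied to $f$ itself, would give $10d\le10^{26}g^2$. This is again a contradiction.
\end{proof}

\section{Dynamical Green's functions and the mass of small discs}\label{GreenSection}

In this section we prove Theorem~\ref{DynTheorem}. We work at one place $v$ at a time, and we write $N_v$ and $\Theta_{k,v}$ for the contributions of $v$ to $N$ and $\Theta_k$. The quantity $\Theta_{k,v}(X)$ makes sense for collections of points in $\PP^1(\CC_v)$.

\subsection{Background}\label{BackgroundSection}

Our reference for the Berkovich line is \cite{BR}, especially Chapters 2 and 8--10. All but countably many points of a segment in $\HH_v$ are of type III. A point $s$ of type III bounds exactly two closed discs, and if $s\ne o_v$ then $D_s$ is one of them.

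For $o\in\HH_v$, let $\langle z,z'\rangle_o$ be the length of $[o,z]\cap[o,z']$. We use the following facts.

\begin{itemize}
\item[(F1)] The map $f$ preserves the type of a point. Every compact segment in $\HH_v$ is a finite union of subsegments on each of which $f$ is injective and multiplies length by a constant. At a point $s$ of type III this constant is the local degree $e(s)$. If $D$ is a closed disc bounded by $s$ and $f(D)\ne\Berk_v$, then $f(D)$ is a closed disc bounded by $f(s)$, the map $D\to f(D)$ has degree $e(s)$, and $s$ is the only preimage of $f(s)$ in $D$.

\item[(F2)] The measure $\mu_v$ is a Radon measure with $f^*\mu_v=d\mu_v$. For each $o\in\HH_v$, the potential $U_o(z)=\int\langle z,z'\rangle_o\,d\mu_v(z')$ is bounded on $\Berk_v$. For all but finitely many $v$, the measure $\mu_v$ is the point mass at the Gauss point.

\item[(F3)] The dynamical Green's function of $f$ at $v$ is the normalized Arakelov Green's function of $\mu_v$, namely
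\[
G_v(x,y)=\langle x,y\rangle_o-U_o(x)-U_o(y)+\int U_o\,d\mu_v .
\]
For distinct $x,y\in\PP^1(K)$, the sum $\sum_vG_v(x,y)$ equals the sum of the canonical heights of $x$ and $y$. It therefore vanishes if both points are preperiodic. See \cite[(1.10) and Corollary A.15]{Baker}.

\item[(F4)] If $\mu_v$ is a point mass, then $f$ has potentially good reduction at $v$. If $f$ has potentially good reduction at every $v$, then it is isotrivial. See \cite[Theorems 3.14 and 1.9]{Baker}.
\end{itemize}

Let us check that the root $o_v$ exists. Define $D_s$ and $m$ temporarily using an arbitrary root $o$. Any two of the sets $D_s$ are nested or disjoint, and
\begin{equation}\label{PotentialFormula}
\langle z,z'\rangle_o=\int_{\HH_v}\one_{D_s}(z)\one_{D_s}(z')\,ds,\qquad U_o(z)=\int_{[o,z]}m\,ds .
\end{equation}
The points with $m>1/2$, together with $o$, form a segment. It has finite length because $U_o$ is bounded. Take $o_v$ to be its far endpoint. The component of $\Berk_v\smallsetminus\{o_v\}$ containing $o$, if there is one, is the complement of a decreasing intersection of sets of measure greater than $1/2$. Every other component is an increasing union of sets $D_s$ of measure at most $1/2$. So $o_v$ has the required property.

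From now on the root is $o_v$. For each integer $k\ge1$, the set $\{m\ge1/k\}$ together with the root is a tree with at most $k$ ends other than the root. Thus $\{m>0\}$ lies in a countable union of segments. Tonelli's theorem and \eqref{PotentialFormula} give $\int U_{o_v}\,d\mu_v=\int_{\HH_v}m^2\,ds$, and hence
\begin{equation}\label{GreenFormula}
G_v(x,y)=\int_{\HH_v}\left(\one_{D_s}(x)-m(s)\right)\left(\one_{D_s}(y)-m(s)\right)ds .
\end{equation}
Since $w$ is at most a constant multiple of $m^2$, each $N_v$ is finite. If $\mu_v$ is a point mass, then it is supported at $o_v$, so $m=0$ and $N_v=0$. Therefore $N<\infty$.

\subsection{Pushing forward the small discs}

\begin{lemma}\label{PushLemma}
For every finite collection $X$ in $\PP^1(\CC_v)$ and every $k\ge1$,
\[
\Theta_{k,v}(X)\le N_v+\Theta_{kd,v}(f(X)).
\]
\end{lemma}

\begin{proof}
Let $j$ and $j'$ be the counting functions of $X$ and $f(X)$. Let $R$ be the set of type III points $s$ with $j(s)\ge1$ and $m(s)<(1-\e)/d$. It lies in the finite union of the paths from $o_v$ to $X$, and
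\begin{equation}\label{Split}
\Theta_{k,v}(X)\le\int_{\HH_v}m\,\one_{m\ge(1-\e)/d}\,ds+\int_Rm\,\min\{1,j/k\}\,ds .
\end{equation}

Let $s\in R$. From $f^*\mu_v=d\mu_v$ we get
\begin{equation}\label{ImageMass}
\mu_v(f(D_s))\le d\,m(s)<1-\e .
\end{equation}
In particular $f(D_s)\ne\Berk_v$. By (F1), $f(D_s)$ is a disc bounded by $f(s)$, and
\[
m(s)=\frac{e(s)}{d}\,\mu_v(f(D_s)).
\]
The factor $e(s)$ is also the factor by which $f$ stretches length at $s$. Changing variables, we find that the last integral in \eqref{Split} equals
\begin{equation}\label{Changed}
\int_{\HH_v}\frac1d\sum_{\substack{s\in R\\ f(s)=s'}}\mu_v(f(D_s))\,\min\{1,j(s)/k\}\;ds' .
\end{equation}

Fix $s'\ne o_v$ of type III. The sum in \eqref{Changed} has at most $d$ terms, and they are of two kinds.

First consider the terms with $f(D_s)=D_{s'}$. By the last assertion of (F1), none of these discs $D_s$ contains another, so they are disjoint. The corresponding numbers $j(s)$ therefore add up to at most $j'(s')$. These terms contribute at most
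\[
\frac{m(s')}{d}\min\{d,\ j'(s')/k\}=m(s')\min\{1,\ j'(s')/(kd)\}
\]
to the integrand.

For any other term, $f(D_s)$ contains the complement of $D_{s'}$. Then \eqref{ImageMass} forces $m(s')>\e$. So these terms contribute at most $\one_{m(s')\ge\e}$ in total.

Thus \eqref{Changed} is at most $\Theta_{kd,v}(f(X))+\int_{\HH_v}\one_{m\ge\e}\,ds$. The lemma follows from \eqref{Split} and the definition of $w$.
\end{proof}

\subsection{Proof of Theorem~\ref{DynTheorem}}

\begin{proof}
Summing Lemma~\ref{PushLemma} over $v$ gives \eqref{Recursion}.

Let $V_v$ be the supremum of $\Theta_{1,v}(\{x\})=U_{o_v}(x)$ over $x\in\PP^1(\CC_v)$. It is finite by (F2). For a collection of $n$ points, the inequality $\min\{1,j/k\}\le j/k$ gives $\Theta_{k,v}\le nV_v/k$. Applying Lemma~\ref{PushLemma} to a single point, we obtain $V_v\le N_v+V_v/d$, and so
\begin{equation}\label{SupBound}
V_v\le2N_v .
\end{equation}
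Applying the lemma twice to $X$, we obtain
\[
\Theta_{1,v}(X)\le2N_v+\Theta_{d^2,v}(f(f(X)))\le2N_v+2nN_v/d^2 .
\]
This proves \eqref{MassBound}.

Suppose that $N_v=0$. By \eqref{SupBound} and \eqref{PotentialFormula}, the monotone function $m$ vanishes on every path from $o_v$ to a point of $\PP^1(\CC_v)$. Hence each component of $\Berk_v\smallsetminus\{o_v\}$ has measure zero. These components are open and $\mu_v$ is Radon, so $\mu_v$ is the point mass at $o_v$. By (F4) this cannot happen for all $v$. Therefore $N>0$.

Finally, let $X$ consist of $n$ distinct preperiodic points. Sum \eqref{GreenFormula} over all $v$ and all ordered pairs of distinct points of $X$. By (F3),
\[
\int q\,ds=0,\qquad q=j(j-1)-2(n-1)jm+n(n-1)m^2 .
\]
We have $q\ge j(j-1)-2j\lambda+\lambda^2$. The right-hand side equals $\lambda^2$ if $j=0$, and equals $(i-\lambda)^2+i-2\lambda$ if $j=i+1\ge1$. In both cases
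\[
(i-\lambda)^2+i\le q+2\lambda\,\one_{j\ge1}.
\]
Integrating this inequality gives \eqref{Variance}.
\end{proof}

\section{An inequality for sections of a ruled surface}\label{SurfaceSection}

\subsection{Choice of a model}

\begin{proof}[Proof of Lemma~\ref{ModelLemma}]
Choose $S$ so that the non-negative integer $\sum_{x\ne y}x\cdot y$ is as small as possible. An elementary transformation at a point lying on $j$ of the sections changes this sum by
\[
(n-j)(n-j-1)-j(j-1)=(n-1)(n-2j).
\]
Hence $j\le n/2$ at every point.

Now let $S$ be any bundle with this property, and let $t$ be a local parameter at $v$. Trivialize $S$ near $v$ so that no section in $X$ passes through $\infty$ over $v$. Then $X\subset\CC[[t]]$. The points over $v$, proper or infinitely near, which lie on a section $x$ correspond to the classes of $x$ modulo $t^\ell$ for $\ell=1,2,\ldots$. The local intersection number of $x$ and $y$ is $\ord_v(x-y)$, which is the number of such classes that they share. This proves \eqref{Noether}.

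To the class $p$ of $x$ modulo $t^\ell$, attach the segment $I_p$ formed by the discs with center $x$ and radius $\exp(-\rho)$, where $\ell-1<\rho<\ell$. Each of these discs contains exactly those points of $X$ which lie in the class. These segments are disjoint, and every type III point with members of $X$ on both sides lies on one of them. The classes containing only one member of $X$ give $j^*=1$. The remaining assertions follow.
\end{proof}

\subsection{Orbifold Euler numbers}

Let $Y$ be a smooth projective surface, and let $\Delta=\sum a_lC_l$, where the $C_l$ are distinct smooth curves and the $a_l\in(0,1]$ are rational. Langer attaches a local orbifold Euler number $\eorb(y)$ to each singular point $y$ of the support of $\Delta$. It depends only on the analytic germ of the pair at $y$. Put
\[
\delta(y)=\eorb(y)-1+\mult_y\Delta,\qquad\chi(Y,\Delta)=\etop(Y)-\sum_la_l\,\etop(C_l).
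\]
Since the $C_l$ are smooth, Langer's global orbifold Euler number is $\chi(Y,\Delta)+\sum_y\delta(y)$. We need the following three results from \cite{Langer}, where they are Theorem 0.1, property (0.2.3) and Lemma 7.1.

\begin{theorem}[Langer]\label{LangerTheorem}
Suppose that $(Y,\Delta)$ is log canonical.
\begin{itemize}
\item[(1)] If a multiple of $K_Y+\Delta$ is effective, then
\[
(K_Y+\Delta)^2\le3\chi(Y,\Delta)+3\sum_y\delta(y).
\]
\item[(2)] We have $\eorb(y)\le(1-\frac12\mult_y\Delta)^2\le 1$. In particular, $\delta(y)\le\frac14(\mult_y\Delta)^2$.
\item[(3)] If $\sigma:(Y',y')\to(Y,y)$ is a finite map of surface germs and $K_{Y'}+\Delta'=\sigma^*(K_Y+\Delta)$ for a boundary $\Delta'$, then $\eorb(y')=(\deg\sigma)\,\eorb(y)$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{LocalLemma}
Suppose that near $y$ we have $\Delta=bE+\sum a_lC_l$, where $E$ is smooth, the $C_l$ are smooth curves through $y$ transverse to $E$, $b\in\{0,1\}$, and $u=\sum a_l\le1$. Then the pair is log canonical at $y$. Moreover, $\delta(y)\le u^2/4$ if $b=0$, and $\delta(y)\le u$ if $b=1$.
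\end{lemma}

\begin{proof}
The divisor $\Delta$ is a convex combination of the normal crossing divisors $bE$ and $bE+C_l$, so the pair is log canonical. For $b=0$, apply Theorem~\ref{LangerTheorem}(2).

For $b=1$, choose coordinates with $E=\{t=0\}$ and $C_l=\{z=x_l(t)\}$, and let $\sigma(\tau,z)=(\tau^k,z)$. The boundary $\Delta'$ in Theorem~\ref{LangerTheorem}(3) is $\{\tau=0\}+\sum a_l\{z=x_l(\tau^k)\}$, which is log canonical for the same reason. Parts (2) and (3) give $\eorb(y)\le1/k$ for every $k$. Hence $\eorb(y)\le0$, that is, $\delta(y)\le u$.
\end{proof}

\subsection{A weighted inequality}

Define
\[
\gamma(u)=\begin{cases}u^2/4&\text{if }u\le1,\\ 0&\text{if }1<u\le2,\\ u/2&\text{if }u>2.\end{cases}
\]

\begin{proposition}\label{WeightedProp}
Let $g\ge1$, let $\alpha\in(0,1)$ be rational, and let $n\ge128/(\e\alpha^3)$. With $X$, $S$ and $\Pcal$ as in Lemma~\ref{ModelLemma},
\[
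\sum_{p\in\Pcal}\left(\frac{\gamma(\alpha j_p)}{\alpha^2}-j_p-\e\right)\le\frac{n(2g-2)}{\alpha}.
\]
\end{proposition}

\begin{proof}
Write $r=2g-2$, $u_p=\alpha j_p$ and $W=\sum_{x\in X}x$.

\emph{Step 1: the numbers on $S$.} Let $F$ be a fiber and let $P=\sum_{x\ne y}x\cdot y$. For $x\ne y$, the line bundle $K_{S/T}+x+y$ has degree zero on the fibers. By adjunction, its restriction to $x$ is the divisor $y|_x$. Therefore
\begin{equation}\label{PairFormula}
K_{S/T}+x+y\sim\sum_v(x\cdot y)_v\,F_v ,
\end{equation}
where $F_v$ is the fiber over $v$ and $(x\cdot y)_v$ is the intersection number over $v$. Averaging over pairs gives the numerical equivalence
\[
K_S+\alpha W\equiv\left(\alpha-\frac2n\right)W+\left(r+\frac{P}{n(n-1)}\right)F .
\]
From $x\cdot y=(x^2+y^2)/2$ we get $W^2=nP/(n-1)$. Using \eqref{Noether}, we find
\begin{equation}\label{OnS}
\begin{aligned}
(K_S+\alpha W)^2&=2(\alpha n-2)r+\frac{\alpha(\alpha n-2)}{n-1}P\\
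&=2(\alpha n-2)r+\sum_{p\in\Pcal}\left(u_p^2-\alpha u_p-h_p\right),
\end{aligned}
\end{equation}
where
\[
h_p=\frac{\alpha(2-\alpha)j_p(j_p-1)}{n-1}\le\frac{2u_pj_p}{n}.
\]
Also $\chi(S,\alpha W)=(\alpha n-2)r$.

\emph{Step 2: the pair $(Y,\Delta)$.} Blow up, in order, all points $p\in\Pcal$ with $u_p>1$. This makes sense because $j_p$ does not increase on passing to infinitely near points. Let $\pi:Y\to S$ be the result. Write $\tilde x$, $\tilde W$ and $E_p$ for the strict transforms of $x$, of $W$ and of the exceptional curve over $p$. Put
\[
\Delta=\alpha\tilde W+\sum_{u_p>1}b_pE_p,\qquad
b_p=\begin{cases}1&\text{if }1<u_p\le8,\\ 0&\text{if }u_p>8.\end{cases}
\]
At every stage, a section meets each fiber transversally at a smooth point. So a point $p$ that is blown up lies on exactly one vertical curve at that stage. Let $b_p^-$ be the coefficient of this curve in $\Delta$; it is $0$ if the curve is a fiber of $S$. Note that $b_p^-=1$ implies $b_p=1$.

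A multiple of $K_Y+\Delta$ is effective. To see this, let $\mathcal E_p$ be the total transform of the exceptional curve over $p$. By \eqref{PairFormula},
\[
K_{Y/T}+\tilde x+\tilde y\sim\sum_v(x\cdot y)_v\,\pi^*F_v+\sum_{u_p>1}\left(1-\one_{p\in x}-\one_{p\in y}\right)\mathcal E_p .
\]
At most $(x\cdot y)_v$ points $p$ over $v$ lie on both sections, and $\mathcal E_p\le\pi^*F_v$ for each of them. So the right-hand side is effective. Averaging over pairs shows that a multiple of $K_{Y/T}+\frac2n\tilde W$ is effective. The claim follows because $\alpha\ge2/n$ and $g\ge1$.

\emph{Step 3: the local terms.} If $j$ sections pass through a point of $Y$, then $\alpha j\le1$. Hence Lemma~\ref{LocalLemma} applies at each singular point $y$ of the support of $\Delta$, and $(Y,\Delta)$ is log canonical. There are three kinds of singular points.
\begin{itemize}
\item Two vertical curves of coefficient $1$ meet at $y$. Here $\delta(y)\le1$. There is one such point for each $p$ with $b_p^-=b_p=1$.
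\item The point $y$ lies on $j\ge1$ sections and on a vertical curve of coefficient $1$. Here $\delta(y)\le\alpha j$. A section meets a curve of coefficient $1$ over $v$ exactly when it passes through a point $p$ over $v$ with $(b_p^-,b_p)=(0,1)$, and this $p$ is unique. So the total contribution is at most the sum of $u_p$ over such $p$.
\item The point $y$ lies on $j\ge2$ sections and on a vertical curve of coefficient $0$. Then $y$ is a point $p\in\Pcal$ with $u_p\le1$, and $\delta(y)\le u_p^2/4$.
\end{itemize}

\emph{Step 4: the inequality.} Blowing up $p$ lowers the self-intersection of the log canonical divisor by $(u_p+b_p^--1-b_p)^2$, and it raises $\chi$ by $1-2b_p$. Combining this with \eqref{OnS}, Step 3 and Theorem~\ref{LangerTheorem}(1), we obtain
\begin{equation}\label{AfterLanger}
\sum_{p\in\Pcal}\left(u_p^2-c_p-\alpha u_p-h_p\right)\le(\alpha n-2)r\le\alpha nr,
\end{equation}
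where $c_p$ is given in terms of $u=u_p$ by the following table.
\[
\begin{array}{l|l|l}
\text{type of }p&c_p&u^2-c_p\\ \hline
u\le1&3u^2/4&u^2/4\\
1<u\le8,\ b_p^-=0&(u-2)^2-3+3u&u-1\\
1<u\le8,\ b_p^-=1&(u-1)^2-3+3&2u-1\\
u>8&(u-1)^2+3&2u-4
\end{array}
\]
If $u\le8$, then $u^2-c_p\ge\gamma(u)$, and $h_p\le2u^2/(\alpha n)\le128/(\alpha n)\le\e\alpha^2$. If $u>8$, then $h_p\le u$ because $j_p\le n/2$, and so $u^2-c_p-h_p\ge u-4\ge\gamma(u)$. In all cases the summand in \eqref{AfterLanger} is at least $\gamma(u_p)-\alpha u_p-\e\alpha^2$. Dividing by $\alpha^2$ gives the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{GeomTheorem}}

\begin{proof}
The equality in the theorem follows from Lemma~\ref{ModelLemma}. Let $\alpha_0=1/(16A)$, and take $n_0=128(32A)^3/\e$. Average the inequalities of Proposition~\ref{WeightedProp} for $\alpha=\alpha_0$ and $\alpha=\alpha_0/2$. If $\Gamma(j)$ denotes the average of the two values of $\gamma(\alpha j)/\alpha^2$, the result is
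\[
\sum_{p\in\Pcal}\left(\Gamma(j_p)-j_p-\e\right)\le48A\,n(g-1).
\]
If $\alpha_0j\le1$, then $\Gamma(j)=j^2/4$. If $1<\alpha_0j\le2$, the term with $\alpha_0/2$ gives $\Gamma(j)\ge j^2/8\ge2Aj$. If $\alpha_0j>2$, the term with $\alpha_0$ gives $\Gamma(j)\ge j/(4\alpha_0)=4Aj$. Hence $\Gamma(j)-j-\e\ge\psi(j)$ for all $j\ge2$, and the theorem follows.
\end{proof}

\end{document}
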